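# A Ray–Knight theorem for Lévy trees: occupation measures from integrated bridges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the occupation measure of Brownian motion indexed by an arbitrary Lévy tree from a single Lévy path. In the scale of cumulative mass, the square of the local time is an integrated, centred Lévy bridge seen from its minimum. In particular, the density of ISE and the distance profile of the Brownian sphere are explicit functionals of one Brownian bridge. The same integrated bridge governs a large class of symmetric Lévy motions, including all symmetric stable processes. It is the potential of an Allen–Cahn equation whose unique monotone solution is the distribution function of the occupation measure. We deduce Le Gall's Markov property for general branching mechanisms, with an explicit Doob transform, and we prove the stochastic differential equation for ISE conjectured by Chapuy and Marckert.

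## 1. Introduction

### 1.1 Previous results

Let $(\ell^x)_{x\in\mathbb R}$ be the local time of Brownian motion indexed by the Brownian tree. Conditioned to have integral one, it is the density of Aldous' integrated super-Brownian excursion, ISE [Al]. After a shift, it is the profile of distances from a typical point of the Brownian sphere. It is continuously differentiable [Su, BJ, CM]. The best known results on its law are the following.

* Le Gall [LG1] proved that $(\ell^x,\dot\ell^x)_{x\ge0}$ is Markov, and asked for a simpler description of its transition kernel.
* Le Gall and Perkins [LP] proved that
$$d\dot\ell^x=4\sqrt{\ell^x}\,dW_x+8\ell^x\,(q'_{\ell^x}/q_{\ell^x})(\dot\ell^x/2)\,dx,$$
where $q_\ell$ is a $3/2$-stable density. They also reduced this equation to a one-dimensional diffusion. Le Gall [LG2] obtained an analogue for the Brownian plane.
* Chapuy and Marckert [CM, Conjecture 7] conjectured a stochastic differential equation for ISE itself. It is suggested in [LP] that such an equation should follow from their result, but this is not pursued. Discrete Markov properties are proved in [CM, MD].

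The continuum results above concern quadratic branching and Brownian motion, and rest on excursion theory for the Brownian snake. For stable branching, regularity, boundary behaviour and one-point laws have been obtained [CH, HYZ]. I know of no construction of the whole profile from a one-dimensional process in that case, or when the motion has jumps.

### 1.2 Setting

Fix a critical or subcritical branching mechanism $\psi\not\equiv0$:
$$\psi(\lambda)=\beta_1\lambda+\beta_2\lambda^2+\int_0^\infty(e^{-\lambda r}-1+\lambda r)\,\pi(dr),\qquad \beta_1,\beta_2\ge0,\quad\int(r\wedge r^2)\,\pi(dr)<\infty .$$
Let $X$ be the Lévy process without negative jumps such that $Ee^{-\lambda X_t}=e^{t\psi(\lambda)}$.

The spatial motion is a real process with generator $\mathcal L$ and resolvent $(R_k)_{k>0}$. It is one of the following:

* **(B)** standard Brownian motion;
* **(J)** a symmetric Lévy process with absolutely continuous resolvent, whose Lévy measure $\nu$ charges every open interval.

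Case (J) includes all symmetric stable processes of index in $(0,2)$.

Under $\mathbb P_\alpha$, let $\mu=\int_0^\infty\mathbf X_t\,dt$ be the total occupation measure of the $(\mathcal L,\psi)$-superprocess started from $\alpha\delta_0$, where $\alpha>0$. If $X$ has infinite variation, then $\mu$ is the sum of the atoms of a Poisson measure with intensity $\alpha\mathbb N$. The canonical measure $\mathbb N$ is the law of the occupation measure of the motion indexed by the $\psi$-Lévy tree [DL, Ch. 4]. Whenever we use $\mathbb N$, infinite variation is assumed.

We define a path $(e_t)_{0\le t\le\sigma}$ in each case.

* For $\mathbb P_\alpha$, it is $X$ stopped at its hitting time $\sigma$ of $-\alpha$.
* For $\mathbb N$, it is an excursion of $X$ above its infimum, under the Itô measure $N$ associated with the local time $-\inf X$. In this case put $\alpha=0$.

Extend $e$ to $\mathbb R$ by $e_{t+\sigma}=e_t-\alpha$. Take $u$ uniform on $[0,\sigma]$ and set
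$$B_t=e_{u+t}-e_u,\qquad 0\le t\le\sigma .$$
This is the cyclic construction of a Lévy bridge from $0$ to $-\alpha$. For $0\le t<\sigma$, put
$$V_t=\frac1\sigma\int_0^\sigma B_s\,ds-B_t,\qquad A_t=\int_0^tV_s\,ds,\qquad Y_t=A_t-\min A, \tag{1}$$
and extend these three functions with period $\sigma$. None of them depends on the spatial motion.

### 1.3 Results

**Theorem 1.** *Almost everywhere, $A$ has a unique minimiser $\tau$ in $[0,\sigma]$, and there is a unique continuous nondecreasing function $F$ on $\mathbb R$ such that*
$$\mathcal LF=Y'(F),\qquad F(-\infty)=\tau-\sigma,\quad F(0)=0,\quad F(+\infty)=\tau. \tag{2}$$
*Here $Y'=V$, and the equation holds in the sense of distributions. The measure $dF$ has the law of $\mu$, under $\mathbb P_\alpha$ or $\mathbb N$ respectively.*

*In case (B), the density $\ell$ of $dF$ and its right derivative are given by*
$$\ell^{Q(t)}=2\sqrt{Y_t},\qquad \dot\ell^{Q(t)}=2V_t,\qquad Q(t)=\int_0^t\frac{ds}{2\sqrt{Y_s}},\qquad \tau-\sigma<t<\tau, \tag{3}$$
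*and $\ell$ vanishes outside the range of $Q$.*

We call a continuous nondecreasing solution of (2) a *kink*.

We normalise ISE as in [Al, CM]. It is $\mu$ under $\mathbb N(\,\cdot\mid\mu(\mathbb R)=1)$ in case (B), with $\psi(\lambda)=\lambda^2/2$. Let $f$ be its density, and let $f_+$ be the translate of $f$ whose support is an interval $[0,\Delta]$.

**Corollary 2.** *Let $b$ be a standard Brownian bridge, and extend $A_t=t\int_0^1b-\int_0^tb$ with period one. Let $\tau$ be its minimiser, and put $\mathsf Y_t=A_{\tau+t}-A_\tau$.*

1. *The function $f_+$ has the law of the function defined by*
$$f_+\Big(\int_0^t\frac{ds}{2\sqrt{\mathsf Y_s}}\Big)=2\sqrt{\mathsf Y_t},\qquad 0\le t\le1 .$$
2. *Consider the Brownian sphere of unit volume, normalised as in [LG1, §7.3]. The radii of the balls of volume $t\in[0,1]$ about the distinguished point $\mathbf x_*$ are jointly distributed as $\int_0^t(8\mathsf Y_s)^{-1/2}ds$.*
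3. *Jointly in law,*
$$\Big(f(0)^2,\ f'(0),\ \max f^2,\ \int ff'^2\Big)=\Big(-4\min A,\ \ 2\int_0^1b,\ \ 4(\max A-\min A),\ \ 4\int_0^1A'^2\Big).$$
*In particular, $f'(0)$ is centred Gaussian with variance $1/3$, and $\log P(\max f>x)\sim-6x^4$ as $x\to\infty$.*

For $\lambda,s\ge0$, put $\gamma=\psi^{-1}(s)$ and
$$\phi(\lambda,s)=\operatorname{sgn}(\lambda-\gamma)\Big(\int_\gamma^\lambda(\psi(r)-s)\,dr\Big)^{1/2}. \tag{4}$$
By Lemma 11 there is a Lévy process $(U,S)$ in $\mathbb R\times\mathbb R_+$ with $Ee^{-\lambda U_\ell-sS_\ell}=e^{\ell\phi(\lambda,s)}$.

The *Langevin process* started from $(y,v)$ is $\big(y+\int_0^t(v-X_s)ds,\ v-X_t\big)$. For the next theorem we assume
$$\liminf_{\theta\to\infty}\ \theta^{-1}|\operatorname{Re}\psi(i\theta)|>0. \tag{H}$$
This holds if $\beta_2>0$, and for all stable mechanisms of index in $(1,2]$. It implies infinite variation.

**Theorem 3.** *Assume (B) and (H). Then $U_\ell$ has a smooth positive density $q_\ell$. Under $\mathbb N$, the process $(\ell^x,\dot\ell^x)_{x\ge0}$ is time-homogeneous Markov, and it is conditionally independent of $(\ell^x)_{x\le0}$ given $(\ell^0,\dot\ell^0)$.*

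*In the time scale $t=\int_0^x\ell$, the pair $(\ell^2/4,\dot\ell/2)$ is the Doob transform of the Langevin process, killed on leaving $\{y>0\}$, by the function*
$$h(y,v)=\frac{q_{2\sqrt y}(v)}{\sqrt{2y}} .$$

For $\psi(\lambda)=2\lambda^2$ we have $\phi(\lambda,0)=\sqrt{2/3}\,\lambda^{3/2}$. Theorem 3 then gives the main theorem of [LG1] and, by Girsanov's theorem, the equation of [LP]. Neither result is used below.

**Theorem 4 (the Chapuy–Marckert equation).** *For $\ell>0$ there is a smooth positive probability density $q_\ell(v,t)$ on $\mathbb R\times(0,\infty)$ such that*
$$\iint e^{-\lambda v-st}q_\ell(v,t)\,dv\,dt=\exp\Big(\ell\,(\lambda-\sqrt{2s})\sqrt{(\lambda+2\sqrt{2s})/6}\Big).$$
*Put $g(d,\ell,m)=2\ell\,(\partial_v\log q_\ell)(d/2,1-m)$. There is a Brownian motion $W$ such that, on $(0,\Delta)$,*
$$df_+'(x)=2\sqrt{f_+(x)}\,dW_x+g\Big(f_+'(x),f_+(x),\int_0^xf_+\Big)dx .$$

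One arXiv version of [CM] has the coefficient $\sqrt{2f}$, which corresponds to dilating space by $2^{1/4}$. The abstract of the published version has $2\sqrt f$, as here.

### 1.4 Method and credits

Theorem 1 is a second-order counterpart of Jeulin's identity for the height profile of the Brownian tree [J]. That identity was extended using $p$-trees in [AMP], and we also use $p$-trees.

The new ingredient is Proposition 5. The density of a branching random walk is exactly the Jacobian of the map from positions to cumulative masses, whatever the step distribution.

Determinants appear in laws of discrete profiles in [BC, TLW]. Our map is a weighted version of the mean-score map of paired comparisons (see [AK]). The cyclic shift of a first-passage path, and the process $U$ in the quadratic case, appear in [LG1]. The "companion diffusion" of [CM] is a time-changed Langevin process.

## 2. A distribution-free identity

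Let $p_0,\dots,p_n>0$ have sum one. The *$p$-tree* is the random rooted tree on $\{0,\dots,n\}$ that gives a tree the probability $\prod_{i\ne\text{root}}p_{\mathrm{par}(i)}$, where $\mathrm{par}(i)$ is the parent of $i$. By Cayley's multinomial formula this is a probability law, and the root is $k$ with probability $p_k$ [Pi].

Let $\varphi$ be a continuous positive probability density with distribution function $\Phi$. Give the vertices positions $x_i$, with independent increments of density $\varphi$ from parent to child. Put
$$m_i(x)=\sum_jp_j\Phi(x_i-x_j).$$

**Proposition 5.** *The variables $m_i-m_0$, $1\le i\le n$, taken modulo one, are independent and uniform. If $\varphi$ is even, this remains true conditionally on the root.*

*Proof.* The vector $(x_i-x_0)_{i\ge1}$ has density $\sum_kD_k$, where
$$D_k=\sum_{\text{trees rooted at }k}\ \prod_{i\ne k}p_{\mathrm{par}(i)}\,\varphi(x_i-x_{\mathrm{par}(i)}).$$
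The matrix $(\partial m_i/\partial x_j)$ has off-diagonal entries $-p_j\varphi(x_i-x_j)$ and zero row sums. By the directed matrix-tree theorem, its $k$-th principal minor of order $n$ is $D_k$.

The matrix annihilates $\mathbf 1=(1,\dots,1)$. Factoring its characteristic polynomial shows that the induced map on $\mathbb R^{n+1}/\mathbb R\mathbf 1$ has determinant $\sum_kD_k$. Thus the density of $(x_i-x_0)$ equals the Jacobian of $(x_i-x_0)\mapsto(m_i-m_0)$.

We claim that this map is injective into $(\mathbb R/\mathbb Z)^n$. Suppose that the numbers $\delta_i=m_i(x)-m_i(x')\in(-1,1)$ are all congruent modulo one, and put $d=x-x'$. Then
$$\delta_i=\sum_jp_j\big[\Phi(x_i-x_j)-\Phi(x'_i-x'_j)\big].$$
Each bracket has the sign of $d_i-d_j$ and has modulus less than one.

If $\delta$ is not constant, it equals some $c$ on a nonempty proper subset $I$, and $c-1$ on $I^c$. Choosing $i$ that minimises $d$ on $I$ gives $c<p(I^c)$. Choosing $i$ that maximises $d$ on $I^c$ gives $c-1>-p(I)$, that is, $c>p(I^c)$. Hence $\delta$ is constant.

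If $d$ were not constant, $\delta$ would be positive at a maximiser of $d$ and negative at a minimiser. So $d$ is constant, which proves the claim.

By the change of variables formula, the image law is Lebesgue measure restricted to a subset of the torus. It has mass one, so it is uniform. If $\varphi$ is even, $D_k/p_k$ does not depend on $k$, so the root is independent of $(x_i-x_0)$. ∎

## 3. Finite branching mechanisms

We first recall the Laplace functional of $\mu$. Let $f$ be bounded and uniformly continuous, with $\inf f>0$. Let time tend to infinity in the occupation-time formula for superprocesses [Li, Ch. 5]. This gives $\mathbb E_\alpha e^{-\langle\mu,f\rangle}=e^{-\alpha u(0)}$, where $u$ is a bounded nonnegative solution of
$$u=R_k\big(f+ku-\psi(u)\big). \tag{5}$$
By the resolvent identity, this equation does not depend on $k$.

**Lemma 6.** *Equation (5) has only one bounded nonnegative solution. If $\psi_n\to\psi$ pointwise and $\mathcal L_n=\mathcal L+\varepsilon_n\partial^2$ with $0\le\varepsilon_n\to0$, then the corresponding measures $\mu_n$ converge in law to $\mu$ under $\mathbb P_\alpha$, for the weak topology.*

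*Proof.* Take $k$ so large that $k\lambda-\psi(\lambda)$ increases on the range of $u$. Taking infima and suprema in (5) gives
$$\psi^{-1}(\inf f)\le u\le\psi^{-1}(\sup f).$$
On a neighbourhood of this interval, $\psi'$ is bounded above and away from zero. For large $k$, the right side of (5) is therefore a strict contraction in the uniform norm. This gives uniqueness, and also the uniform continuity of $u$.

By convexity, the contraction constant is uniform for large $n$. Moreover $R^n_kg\to R_kg$ uniformly for bounded uniformly continuous $g$. Hence $u_n\to u$ uniformly. Our test functions include the positive constants, so weak convergence in law follows. ∎

Call $\psi$ *finite* if $\beta_2=0$ and $\pi$ has finite mass $|\pi|$. Then
$$\psi(\lambda)=a\lambda-\int(1-e^{-\lambda r})\,\pi(dr),\qquad a\ge\int r\,\pi(dr),\quad a>0,$$
and $X$ is a compound Poisson process with drift $-a$.

**Proposition 7.** *Let $\psi$ be finite, and let the motion be any symmetric Lévy process with a nonzero Gaussian part. Under $\mathbb P_\alpha$, one can couple $\mu$ and $B$ so that $A$ has a unique minimiser in $[0,\sigma]$ and $\mu=dF$ for a kink $F$.*

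*Proof.* **Step 1: a branching random walk.** The density $G$ of $R_a$ is even, continuous and positive. Put $\varphi=aG$.

Start with an individual of weight $r_0=\alpha$ at $x_0=0$. An individual of weight $r$ at $x$ has children, whose positions and weights form a Poisson measure with intensity $rG(x'-x)\,dx'\,\pi(dr')$. Apart from the ancestor, the mean number of children is $a^{-1}\int r\,\pi(dr)\le1$, so the population is finite.

Consider the measure $\sum_ir_iG(x-x_i)\,dx$. By the branching property its Laplace functional is $e^{-\alpha u(0)}$, where $u$ is bounded and
$$u=R_a\Big(f+\int(1-e^{-ru})\,\pi(dr)\Big).$$
This is (5) with $k=a$. We may therefore take this measure as $\mu$. Its mass is $\sigma=a^{-1}\sum_ir_i$.

**Step 2: the cumulative masses.** Label the $n$ individuals other than the ancestor in uniform random order. The joint law of $n$, the tree, the weights and the positions is
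$$\frac{e^{-|\pi|\sigma}}{n!}\prod_{i=1}^nr_{\mathrm{par}(i)}\,G(x_i-x_{\mathrm{par}(i)})\,dx_i\,\pi(dr_i).$$
Given the weights, this is the model of Section 2 with $p_i=r_i/(a\sigma)$, conditioned to have root $0$.

Put $M(x)=\mu((-\infty,x])$ and $s_i=M(x_i)=\sigma m_i$. Let $t_i\in[0,\sigma)$ be $s_i-s_0$ modulo $\sigma$. By Proposition 5, the law of $(n,(r_i,t_i)_{1\le i\le n})$ is
$$\frac{\alpha}{a\sigma}\cdot\frac{e^{-|\pi|\sigma}}{n!}\prod_{i=1}^n\pi(dr_i)\,\mathbf 1_{[0,\sigma)}(t_i)\,dt_i. \tag{6}$$

Now consider the randomly labelled jumps of $X$ before it hits $-\alpha$. Their law is (6), with $\alpha/(a\sigma)$ replaced by the indicator that the path first hits $-\alpha$ at time $\sigma$.

For any configuration, the cyclic shifts with this first-passage property are the times at which the extended path attains a new minimum. That minimum decreases at speed $a$, by $\alpha$ per period. These shifts therefore occupy a proportion $\alpha/(a\sigma)$ of the circle. Hence (6) is the law of the jumps of $B$, and we may set
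$$B_t=-at+\sum_{i\ge1}r_i\mathbf 1_{\{t_i\le t\}}.$$

**Step 3: the equation.** We have $M=\sum_ir_iR_a\mathbf 1_{[x_i,\infty)}$, and $M$ is strictly increasing. Therefore
$$\mathcal LM=w(M),\qquad w(s)=as-\sum_{i\ge0}r_i\mathbf 1_{\{s_i\le s\}},\quad 0\le s\le\sigma .$$
Let $I=\{i:s_i\le s\}$ and $r_I=\sum_{i\in I}r_i$. Since $\Phi(z)+\Phi(-z)=1$,
$$\int_0^sw=\frac{as^2}2-r_Is+\sum_{i\in I}r_is_i=\frac{(as-r_I)^2}{2a}+\frac1a\sum_{i\in I,\,j\notin I}r_ir_j\Phi(x_i-x_j).$$
This is positive for $0<s<\sigma$ and zero at both endpoints.

Extend $w$ periodically, noting that $w(0)=w(\sigma)=0$. The functions $w(s_0+t)$ and $V_t$ have the same slope and the same jumps, and both have mean zero. They are thus equal. It follows that $\tau=\sigma-s_0$ is the unique minimiser of $A$, and that $F=M-s_0$ is a kink. ∎

## 4. Uniqueness and stability of kinks

This section is deterministic. Call a càdlàg path $B$ on $[0,\sigma]$ *admissible* if:

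* it has no negative jumps;
* $B_0=0\ge B_\sigma=B_{\sigma-}$;
* the function $A$ in (1) has a unique minimiser $\tau$ in $[0,\sigma]$.

Since $A_0=A_\sigma$, we then have $0<\tau<\sigma$. Write $J=(\tau-\sigma,\tau)$. The periodic function $V$ has no positive jumps, and $V_{\tau-}\le0\le V_\tau$. Hence $V$ is continuous at $\tau$ and vanishes there.

In case (J) we use two facts. Let $F$ be bounded, nondecreasing and nonconstant, and suppose that $\mathcal LF=w$ in the sense of distributions, with $w$ bounded.

**(a)** Mollification gives $F=R_k(kF-w)$ almost everywhere. The right side is the convolution of an integrable function with a bounded one, so it is continuous. Thus $F$ is continuous and the identity holds everywhere.

**(b)** If $F=c$ on an open interval, then $w(x)=\int(F(x+z)-c)\,\nu(dz)$ almost everywhere on that interval. This expression is strictly increasing in $x$, because $\nu$ charges every interval.

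**Lemma 8.** *An admissible path has at most one kink. In case (B) the kink exists and is given by (3).*

*Proof.* In case (B), the equation $F''=2V(F)$ shows that $F'$ is Lipschitz. It is also integrable, so it vanishes at infinity. Multiplying the equation by $F'$ and integrating gives $F'=2\sqrt{Y(F)}$.

Since $Y>0$ on $J$, the function $F$ is the inverse of $Q$ as long as it takes values in $J$. By monotonicity it is constant on either side of that interval. Conversely, this function is a kink, because $V_\tau=0$.

In case (J), a kink is strictly increasing by (b). Let $Q:J\to\mathbb R$ be its inverse. Put
$$\nu_k(dz)=k^2R_k(0,dz),\qquad H_k(z)=\operatorname{sgn}(z)\,\nu_k((|z|,\infty)).$$
The measures $\nu_k$ are finite, symmetric and diffuse. They converge vaguely to $\nu$ away from zero, because $\int g\,d\nu_k=kR_k\mathcal Lg(0)$ for test functions $g$ vanishing near zero.

By (a) and Fubini's theorem, at $x=Q(t)$,
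$$kR_k(V\circ F)(x)=\int\big(F(x+z)-F(x)\big)\nu_k(dz)=\int_JH_k\big(Q(s)-Q(t)\big)\,ds. \tag{7}$$
As $k\to\infty$, the left side converges boundedly to $V_t$ at every continuity point $t$ of $V$.

Let $Q_1,Q_2$ be the inverses of two kinks, and put $g_t=\arctan(Q_1(t)-Q_2(t))$. Subtract the two versions of (7), multiply by $g_t$, and integrate over $J$. Since $H_k$ is odd, we obtain
$$\iint_{t<s}\nu_k(I_{s,t})\,|g_s-g_t|\,ds\,dt\longrightarrow0,$$
where $I_{s,t}$ is the open interval with endpoints $Q_1(s)-Q_1(t)$ and $Q_2(s)-Q_2(t)$.

By Fatou's lemma and the assumption on $\nu$, the interval $I_{s,t}$ is empty for almost all $(s,t)$. So $Q_1-Q_2$ is constant, and it vanishes at $0$. ∎

We write $B^n\to B$ if $\sigma_n\to\sigma$ and $B^n(\sigma_n\cdot)\to B(\sigma\cdot)$ in the Skorokhod space on $[0,1]$.

**Lemma 9.** *Let $B^n\to B$, all admissible. Let $F_n$ be a kink for $B^n$ and $\mathcal L+\varepsilon_n\partial^2$, where $\varepsilon_n\to0$, and $\varepsilon_n=0$ in case (B). If $dF_n\to\mu$ weakly, then $\mu=dF$, where $F$ is a kink for $B$ and $\mathcal L$.*

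*Proof.* We have $A^n\to A$ locally uniformly, so $\tau_n\to\tau$. In case (B), it follows that $Q_n\to Q$ pointwise on $J$. This suffices, since $dF_n$ is the image of Lebesgue measure under $Q_n$.

In case (J), put $F(x)=\tau-\sigma+\mu((-\infty,x])$. Then $F_n\to F$ boundedly almost everywhere. The functions $V^n\circ F_n$ are uniformly bounded, so along a subsequence they have a weak-$*$ limit $w$. Passing to the limit in the equation gives $\mathcal LF=w$. By (a), $F$ is continuous. Hence $F_n\to F$ uniformly and $F(0)=0$.

Suppose that $F$ is constant on an open interval, and take $x<x'$ in it. Then $0\le F_n(x')-F_n(x)\to0$. Since $V$ has no positive jumps, Skorokhod convergence gives
$$\limsup_n\big[V^n(F_n(x'))-V^n(F_n(x))\big]\le0 .$$
So $w$ is almost everywhere nonincreasing on the interval, which contradicts (b).

Thus $F$ is strictly increasing. For all but countably many $x$, the point $F(x)$ is then a continuity point of $V$. Consequently $w=V\circ F$. ∎

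## 5. Proofs of Theorem 1 and Corollary 2

**Lemma 10.** *The random path $B$ is almost everywhere admissible.*

*Proof.* Only the uniqueness of the minimiser needs proof. Put $I(t)=\int_0^te$.

*The case $\alpha>0$.* Let
$$c(u)=\sigma^{-1}\int_u^{u+\sigma}e=c(0)-\alpha u/\sigma,\qquad K_u(t)=I(t)-c(u)t .$$
For the shift $u$, we have $A_t=K_u(u)-K_u(u+t)$ on $[0,\sigma]$. Also $K_u(t+\sigma)-K_u(t)=\alpha(u-t)$. Therefore the maximisers of $K_u$ on $[u,u+\sigma]$ are its maximisers on $\mathbb R$.

The convex function $c\mapsto\max_t(I(t)-ct)$ is differentiable outside a countable set, and at points of differentiability the maximiser is unique. Given $e$, the variable $c(u)$ has a diffuse law. The claim follows.

*The case $\alpha=0$.* Here a shift only translates $V$. It suffices to show that $I(t)-\bar et$ has a unique maximiser on $[0,\sigma]$, where $\bar e=I(\sigma)/\sigma$. This function vanishes at both endpoints and is positive just before $\sigma$, so its maximisers are interior.

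If there are two, there are rationals $0<q_1<q_2<q_3<\sigma$ such that $c=\bar e$ solves
$$\max_{[q_2,q_3]}(I(t)-ct)-\max_{[0,q_1]}(I(t)-ct)=0 .$$
The left side is strictly decreasing in $c$. Its zero is thus determined by $e$ on $[0,q_3]$.

By the Markov property at $q_3$, it remains to show that $\int_0^{T_y}(X_t+c')\,dt$ has no atom. Here $y>0$ and $c'$ are arbitrary, and $T_y$ is the hitting time of $-y$. Decompose $X$ into its excursions $e^j$ above the infimum, with lengths $\sigma_j$ and starting levels $-z_j$. The integral equals
$$\sum_j\Big(\int e^j+(c'-z_j)\sigma_j\Big).$$
Given all the other data, the variable $z_j$ of the longest excursion is uniform on $[0,y]$. So there is no atom. ∎

**Proof of Theorem 1 under $\mathbb P_\alpha$.** Let $\psi_n$ be the finite mechanism with linear coefficient $\beta_1$ and Lévy measure
$$\pi_n=\pi|_{(1/n,\infty)}+2\beta_2n^2\delta_{1/n}. \tag{8}$$
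Then $\psi_n\to\psi$, and $X^n\to X$ in law in the Skorokhod space.

The process $X$ is continuous at its hitting time of $-\alpha$, and it goes strictly below $-\alpha$ immediately afterwards. Hence the stopped paths converge in law, and so do their uniform shifts $B^n$.

Take $\varepsilon_n=0$ in case (B) and $\varepsilon_n=1/n$ in case (J). Couple $(B^n,\mu_n)$ by Proposition 7, with motion $\mathcal L+\varepsilon_n\partial^2$. By Lemma 6 these pairs are tight, and any limit $(B,\mu)$ has the required marginals.

By Skorokhod's representation and Lemmas 9 and 10, $\mu=dF$ for a kink $F$ of $B$. By Lemma 8 this kink is unique, so $\mu$ is a measurable function of $B$.

**Proof of Theorem 1 under $\mathbb N$.** Under $\mathbb P_\alpha$, the measure $\mu$ is built from a Poisson collection with intensity $\alpha\mathbb N$. The path $e$ is built from a Poisson collection of excursions with intensity $\alpha N$. The masses in the first collection and the lengths in the second have the same intensity, since both sums have Laplace exponent $\alpha\psi^{-1}$.

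Let $\delta>0$ be small, with $N(\sigma=\delta)=0$. As $\alpha\to0$, we have $\mathbb P_\alpha(\sigma>\delta)\sim\alpha N(\sigma>\delta)$. The probability that exactly one piece has size greater than $\delta$ has the same asymptotics. On this event, the remaining pieces tend to zero in probability, in total size and in the uniform norm of the path.

Conditionally on $\sigma>\delta$, the law of $\mu$ therefore converges to $\mathbb N(\,\cdot\mid\mu(\mathbb R)>\delta)$. Likewise the law of $B$ converges to its law under $N(\,\cdot\mid\sigma>\delta)$. Apply Lemmas 8–10 to a subsequential limit of the conditioned couplings, and then let $\delta\to0$. ∎

**Proof of Corollary 2.** For $\psi(\lambda)=\lambda^2/2$, the process $X$ is a standard Brownian motion. By scaling, Theorem 1 holds conditionally on $\sigma=1$. By Vervaat's theorem, $B$ is then a Brownian bridge. Since ISE has compact support, (3) gives part 1 and the identity in part 3.

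Distances from $\mathbf x_*$ in the Brownian sphere are the labels minus their minimum, for $\psi(\lambda)=2\lambda^2$ [LG1, §7.3]. This choice of $\psi$ multiplies $B$, and hence $Y$, by two. Part 2 follows.

Finally, $\operatorname{Var}\int_0^1b=1/12$, and $\operatorname{Var}(A_{t+d}-A_t)=d^2(1-d)^2/12$. The latter has maximum $1/192$. The standard tail estimate for Gaussian suprema gives $\log P(\max A-\min A>z)\sim-96z^2$. Take $z=x^2/4$. ∎

## 6. The Langevin process at its minimum

From now on the motion is Brownian.

**Lemma 11.** *There is a Lévy process $(U,S)$ with exponent (4). It has nonnegative jumps, and $S_\ell>0$ almost surely for $\ell>0$. If $\psi$ is finite and $\kappa=\sqrt{2a}$, then*
$$\phi(\lambda,s)=\frac{\kappa\lambda}2-\frac s\kappa-\int(1-e^{-\lambda r-st})\,\Pi(dr,dt) \tag{9}$$
*for a finite measure $\Pi$ on $(0,\infty)^2$.*

*Proof.* Let $\psi$ be finite. Run the branching random walk of Proposition 7 on $(0,\infty)$, with the kernel
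$$G^+(x,y)=\kappa^{-1}\big(e^{-\kappa|x-y|}-e^{-\kappa(x+y)}\big).$$
Start from weight $r$ at $x$. The pair $\big(\sum_ir_ie^{-\kappa x_i},\ \sum_ir_i\int_0^\infty G^+(x_i,y)\,dy\big)$ has Laplace transform $e^{-ru(x)}$ at $(\lambda,s)$, where
$$u(x)=\lambda e^{-\kappa x}+\int_0^\infty G^+(x,y)\Big[s+\int(1-e^{-ru(y)})\,\pi(dr)\Big]dy .$$

Thus $u$ is bounded, $u(0)=\lambda$, and $u''/2=\psi(u)-s$. The function $(u-\gamma)^2$ is convex and bounded, so $u$ is monotone. The equation forces $u\to\gamma$ and $u'\to0$ at infinity. Multiplying it by $u'$ and integrating gives $u'(0)=-2\phi(\lambda,s)$.

On the other hand, differentiating the integral equation gives
$$-\frac{u'(0)}2=\frac{\kappa\lambda}2-\frac s\kappa-\int_0^\infty e^{-\kappa y}dy\int\pi(dr)\,(1-e^{-ru(y)}).$$
Each $e^{-ru(y)}$ is the Laplace transform of a law on $(0,\infty)^2$. This proves (9).

For general $\psi$, use the approximation (8). Then $\phi_n\to\phi$ pointwise, and $\phi$ is continuous at the origin. By the continuity theorem, $(U^n,S^n)$ converges in law to a Lévy process with nonnegative jumps and exponent $\phi$. Finally, $S_\ell>0$ because $\phi(0,s)\to-\infty$ as $s\to\infty$. ∎

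Define a measure $\eta$ on $E=(0,\infty)\times\mathbb R\times(0,\infty)$ by
$$\eta=\frac1{\sqrt2}\int_0^\infty P\big((\ell^2/4,\,-U_\ell,\,S_\ell)\in\cdot\big)\,d\ell .$$
Under $P_z$, let $Z=(Y,V)$ denote the Langevin process started from $z$.

**Lemma 12.** *If $\psi$ is finite, then*
$$\eta=\sqrt a\int_0^\infty P_{(0,0)}\big((Z_t,t)\in\cdot\,;\ Y\ge0\text{ on }[0,t]\big)\,dt .$$

*Proof.* For $p,\lambda,s>0$, put
$$\hat\eta=\int e^{-py+\lambda v-st}\,d\eta=2^{-1/2}\int_0^\infty e^{-p\ell^2/4+\ell\phi}\,d\ell .$$
Integrate by parts in $\ell$, and use $2\phi\,\partial_\lambda\phi=\psi-s$ and (9). This gives
$$\big(s+p\,\partial_\lambda-\psi(\lambda)\big)\hat\eta=\sqrt2\,\partial_\lambda\phi=\sqrt a-\sqrt2\int re^{-\lambda r-st}\,\Pi(dr,dt).$$

Let $\mathsf J$ be the kernel that moves $v$ to $v-r$ with weight $\pi(dr)$. Let $\varrho$ be the image of $\sqrt2\,r\,\Pi(dr,dt)$ under $(r,t)\mapsto(0,-r,t)$. By uniqueness of Laplace transforms, we have, as distributions on $\mathbb R^3$,
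$$(\partial_t+v\partial_y+a\partial_v+|\pi|)\,\eta=\sqrt a\,\delta_0+\eta\mathsf J-\varrho .$$
All these measures are carried by $\{t\ge0\}$. Integrating along characteristics gives $\eta=(\sqrt a\,\delta_0+\eta\mathsf J-\varrho)K$, where
$$K\big((y,v,t),\cdot\big)=\int_0^\infty e^{-|\pi|u}\,\delta_{(y+vu+au^2/2,\ v+au,\ t+u)}\,du .$$

By (9), $-U_\ell\le\kappa\ell/2$. Hence $\eta$ and $\eta\mathsf J$ are carried by
$$D=\{y\ge0,\ v\le\sqrt{2ay}\}.$$
Characteristics preserve $v^2-2ay$. One that starts in $D$ can leave $D$ only by entering $\{y<0\}$, and then it never returns to $D$. In particular, $\varrho K(D)=0$. Restricting to $D$, we get
$$\eta=(\sqrt a\,\delta_0+\eta\mathsf J)K^+,$$
where $K^+$ is $K$ with the characteristic killed when $y$ becomes negative.

The right side of the lemma satisfies the same equation, by decomposition at the last jump. Both measures have finite norm $\int e^{-t}d|\cdot|$; for $\eta$ this holds because $\phi(0,1)<0$. For this norm, $\mathsf JK^+$ has operator norm at most $|\pi|/(1+|\pi|)<1$. So the two measures coincide. ∎

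**Proposition 13.** *Let $\psi$ be arbitrary. Consider $Z$ on $[0,T]$ under the measure $\int_{\mathbb R}dv\int_0^\infty dT\,P_{(0,v)}$. Let $m$ be the minimum of $Y$ on $[0,T]$, attained at time $\vartheta$. On $\{0<\vartheta<T\}$, the pair*
$$\big((-m,\,-V_0,\,\vartheta),\ (Y_T-m,\,V_T,\,T-\vartheta)\big)$$
*has law $\eta\otimes\eta$.*

*Proof.* As in Lemma 10, for given $X$ and $T$ the minimiser is unique for all but countably many $v$.

Suppose first that $\psi$ is finite. An interior minimum occurs at a time $t$ at which $X$ is continuous and $X_t=v$. Since $X$ has slope $-a$ between jumps,
$$\int dv\sum_{t<T:\,X_t=v}g(t,v)=a\int_0^Tg(t,X_t)\,dt\qquad\text{for }g\ge0 .$$
Fix $t$ and take $v=X_t$. The two processes
$$(Y_{t-u}-Y_t,\,-V_{t-u})_{u\le t}\qquad\text{and}\qquad(Y_{t+u}-Y_t,\,V_{t+u})_{u\le T-t}$$
are then independent Langevin processes started from $(0,0)$, up to the convention at jump times. The time $t$ is a minimiser exactly when both first coordinates stay nonnegative. Lemma 12 now gives the result.

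For general $\psi$, use (8), and realise $X^n\to X$ almost surely. Test against a continuous function with compact support in $E^2$. The integrand is bounded, and it vanishes for $(v,T)$ outside a fixed compact set. It converges whenever the limiting minimiser is unique and $X$ is continuous at $T$. Dominated convergence therefore applies. Finally, $\eta_n\to\eta$ vaguely, by the proof of Lemma 11. ∎

## 7. Proofs of Theorems 3 and 4

Assume (H) throughout this section.

### 7.1 The function $h$

Write $\phi(\lambda)=\phi(\lambda,0)$. By analytic continuation,
$$\phi(i\theta)^2=i\int_0^\theta\psi(iu)\,du .$$
For large $\theta$, condition (H) gives $|\operatorname{Im}\phi(i\theta)^2|\ge c\theta^2$. We also have $|\phi(i\theta)|\le C\theta^{3/2}$. Hence $|\operatorname{Re}\phi(i\theta)|\ge c'\theta^{1/2}$. It follows that $q_\ell(v)$ exists and is smooth in $(\ell,v)$, with bounded derivatives locally uniformly in $\ell$.

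Since $\phi(\lambda)/\lambda\to\infty$, the process $U$ has infinite variation. So $U_\ell$ has full support [Sa, Thm 24.10], and $q_{\ell/2}$ is positive on a dense open set. Thus $q_\ell=q_{\ell/2}*q_{\ell/2}$ is positive everywhere.

Let $\check\eta$ be the image of $\eta$ under $v\mapsto-v$. The substitution $\ell=2\sqrt y$ shows that its $(y,v)$-marginal is $h(y,v)\,dy\,dv$. Direct differentiation gives
$$\partial_\lambda\partial_y\big(\ell^{-1}e^{\ell\phi(\lambda,s)}\big)=(\psi(\lambda)-s)\,\ell^{-1}e^{\ell\phi(\lambda,s)}. \tag{10}$$

For $s=0$, this is the Laplace transform in $v$ of the equation $(v\partial_y+\mathcal K)h=0$, where $\mathcal K$ is the generator of $-X$. Let $\zeta$ be the exit time of $Z$ from $\{y>0\}$. By Itô's formula, $h(Z)$ is a positive local martingale before $\zeta$. So $h$ is excessive for the killed process, and its Doob transform $(P^h_z)$ is strong Markov [CW, Ch. 11].

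### 7.2 The profile seen from its left end

Under $N$, with the notation (1), put
$$\mathbf Z_t=(Y_{\tau+t},V_{\tau+t}),\qquad 0\le t\le\sigma .$$
By (3), $\mathbf Z_t$ is the value of $(\ell^2/4,\dot\ell/2)$ at the point $x$ such that $\mu((-\infty,x])=t$. The origin of space corresponds to $t=\sigma-\tau$. This time is uniform on $[0,\sigma]$ given $\mathbf Z$, because of the uniform shift.

Let $\mathbf M$ be the law of $\mathbf Z$ under $\sigma^{-1}N$. Then
$$(\mathbf Z,\sigma-\tau)\ \text{ has law }\ \mathbf M(d\mathbf Z)\,\mathbf 1_{\{0<t<\sigma\}}\,dt\ \text{ under }N. \tag{11}$$

By (H), the characteristic function of $(\int_0^tX,X_t)$ decays exponentially. The Langevin process therefore has continuous transition densities. Let $P^t_{z,z'}$ be its bridge measure, whose total mass is the transition density [FPY].

**Lemma 14.** *For every nonnegative measurable $\Gamma$,*
$$\begin{aligned}&\mathbf M\Big[\iint_{0<t_1<t_2<\sigma}\Gamma\big(t_1,\mathbf Z_{[t_1,t_2]},\sigma-t_2\big)\,dt_1\,dt_2\Big]\\&\qquad=\int\eta(dz,dt_1)\int\check\eta(dz',du)\int_0^\infty dt\;P^t_{z,z'}\big[\Gamma(t_1,Z,u);\ t<\zeta\big].\end{aligned} \tag{12}$$

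*Proof.* Let $\rho_s$ be the density of $X_s$. We use Vervaat's theorem for spectrally one-sided Lévy processes of infinite variation with continuous densities [Mi]. It says that $N(\sigma\in ds)=s^{-1}\rho_s(0)\,ds$, and that the excursion of length $s$ is the bridge from $0$ to $0$ shifted at its minimum. The bridge is invariant under cyclic shifts. So, given $\sigma=s$, the path $B$ is this bridge.

Disintegrate further according to the value $\int_0^sB=sv$. The Jacobian $s$ cancels the factor $s^{-1}$. Hence the law of $(A,V)$ on $[0,\sigma]$ under $N$ is
$$\int_0^\infty ds\int_{\mathbb R}dv\;P^s_{(0,v),(0,v)} .$$

By (11), with $t_2=\sigma-\tau$ and $t_1=T-\tau$, the left side of (12) equals
$$N\Big[\int_\tau^\sigma\Gamma\big(T-\tau,(Y,V)_{[T,\sigma]},\tau\big)\,dT\Big].$$
Cut the loop $(A,V)$ at time $T$. By the Markov property of bridges, the first arc has law $\int dv\int dT\,P_{(0,v)}$. Given the first arc, the second has law $\int dt\,P^t_{Z_T,Z_0}$.

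The condition $\tau<T$ means that the first arc has an interior minimum $m$ and that the second arc stays above $m$. Translate the first coordinate by $-m$ and apply Proposition 13. This gives (12). ∎

### 7.3 Proof of Theorem 3

In (12), take $\Gamma$ independent of its last variable. The $z'$-marginal of $\check\eta$ is $h(z')\,dz'$, so the right side becomes
$$\int\eta(dz,dt_1)\,h(z)\int_0^\infty dt\;P^h_z\big[\Gamma(t_1,Z_{[0,t]});\ t<\zeta\big].$$
Paths are right-continuous. Hence, for almost every $t_1$, the process $(\mathbf Z_{t_1+t})_{t<\sigma-t_1}$ is an $h$-process under the finite measure $\mathbf M(\,\cdot\,;\sigma>t_1)$, with some initial distribution.

Since $t_1$ can be arbitrarily small, $\mathbf Z$ is Markov under $\mathbf M$ at every positive time, with transitions $P^h$.

Integrate this Markov property over time and use (11). Under $N$, given $\mathbf Z$ up to time $\sigma-\tau$, the remaining path has law $P^h_z$, where $z=((\ell^0)^2/4,\dot\ell^0/2)$. The first part of the path determines $(\ell^x)_{x\le0}$.

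By (3), the process $(\ell^x,\dot\ell^x)_{x\ge0}$ is $(2\sqrt Y,2V)$ along the second part, time-changed by the inverse of the continuous additive functional $\int dt/(2\sqrt{Y_t})$. The cemetery state corresponds to $(0,0)$. Such a time change of a strong Markov process is time-homogeneous Markov. ∎

### 7.4 Proof of Theorem 4

For $\psi(\lambda)=\lambda^2/2$ we have $\gamma=\sqrt{2s}$, and (4) gives
$$\phi(\lambda,s)=(\lambda-\gamma)\sqrt{(\lambda+2\gamma)/6}.$$
This is the exponent in the statement. It satisfies $\phi(c\lambda,c^2s)=c^{3/2}\phi(\lambda,s)$.

*Smoothness.* Let $e^{-\chi(\theta_1,\theta_2)}$ be the modulus of the characteristic function of $(U_1,S_1)$. Then $\chi(c\theta_1,c^2\theta_2)=c^{3/2}\chi(\theta_1,\theta_2)$.

The zero set of $\chi$ is a closed subgroup of $\mathbb R^2$, invariant under these dilations. If it were nontrivial, it would contain a coordinate axis. This is impossible, because $U$ and $S$ are nondegenerate stable processes, of indices $3/2$ and $3/4$. Hence $\chi\ge c(|\theta_1|^{3/2}+|\theta_2|^{3/4})$. So $(U_\ell,S_\ell)$ has a density $q_\ell(v,t)$ that is smooth in all three variables.

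*Positivity.* The density of $\check\eta$ is
$$h_t(y,v)=q_{2\sqrt y}(v,t)/\sqrt{2y}.$$
By (10), it solves $\partial_th_t=v\,\partial_yh_t+\frac12\partial_v^2h_t$. Itô's formula and Fatou's lemma give
$$h_t(z)\ge E_z\big[h_{t/2}(Z_{t/2});\ t/2<\zeta\big].$$
By scaling, $h_{t/2}$ is not identically zero. By the support theorem for Brownian motion, the killed process at time $t/2$ charges every open subset of $\{y>0\}$. Hence $h_t>0$.

*The equation.* Disintegrate (12) in $\sigma$, and use scaling to take $\sigma=1$. For almost every $0<t_1<t_2<1$, the law of $\mathbf Z_{[t_1,t_2]}$ under $N(\,\cdot\mid\sigma=1)$ is a fixed constant times
$$\int_{y>0}dy\,dv\;h_{t_1}(y,-v)\,E_{(y,v)}\big[\ \cdot\ h_{1-t_2}(Z_{t_2-t_1});\ t_2-t_1<\zeta\big].$$

Write $\mathbf Z=(\mathsf Y,\mathsf V)$. Relative to the Langevin process started at time $t_1$, its density process is thus $h_{1-t}(\mathbf Z_t)/h_{1-t_1}(\mathbf Z_{t_1})$. Apply Girsanov's theorem, and let $t_1\to0$ and $t_2\to1$. This gives a Brownian motion $\widetilde W$, in the filtration of $\mathbf Z$, such that
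$$d\mathsf V_t=d\widetilde W_t+(\partial_v\log h_{1-t})(\mathsf Y_t,\mathsf V_t)\,dt,\qquad0<t<1 .$$

Finally, put $M(x)=\int_0^xf_+$. These are stopping times, since $M$ is the inverse of $t\mapsto\int_0^tds/(2\sqrt{\mathsf Y_s})$. By (3),
$$f_+(x)=2\sqrt{\mathsf Y_{M(x)}},\qquad f_+'(x)=2\mathsf V_{M(x)}.$$
The continuous martingale $\widetilde W_{M(x)}$ has bracket $\int_0^xf_+$. It therefore equals $\int_0^x\sqrt{f_+}\,dW$ for a Brownian motion $W$, possibly on an enlarged space. Substituting $t=M(x)$ and $dt=f_+(x)\,dx$ gives the stated equation. ∎
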